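\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\VV{\mathbb{V}}
\newcommand\TT{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand{\Qbar}{\overline{\QQ}}

\title{Integral points on complements of dual hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^N_R$ be a smooth hypersurface of degree at least three over a finitely generated normal domain $R$ of characteristic zero. We show that only finitely many hyperplanes are transversal to $X$ over $R$. This proves the Lang--Vojta conjecture for the complement of the dual variety of $X$, in every dimension and degree. Over number rings we also let $X$ vary, and obtain finiteness for all transversal pairs whose affine equation has a simple critical point. The proofs combine the Subspace Theorem on \'etale covers of a moduli space with the Hodge theory of the forms $g^{-s}dx$.
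\end{abstract}

\maketitle

\section{Introduction}

The Lang--Vojta conjecture predicts that there are few hypersurfaces with good reduction outside a given finite set of primes. Two results in arbitrarily large dimension support this prediction.
\begin{description}
\item[Lawrence--Venkatesh] If the dimension is large, and the degree is large in terms of the dimension, the smooth hypersurfaces over $\ZZ[1/m]$ are not Zariski dense in their Hilbert scheme \cite{LV}.
\item[Lawrence--Sawin] An abelian scheme of dimension at least four over a ring of $S$-integers contains only finitely many smooth hypersurfaces in a given ample class \cite{LS}.
\end{description}

We prove a finiteness theorem of the second kind in which the ambient variety is an arbitrary smooth hypersurface. Fix integers $N\geq 2$ and $d\geq 3$. A \emph{smooth pair} over a ring $R$ consists of an $R$-smooth hypersurface $X\subset\PP^N_R$ of degree $d$ and a hyperplane $H\subset\PP^N_R$ meeting $X$ transversally in every fibre. An \emph{arithmetic ring} is a normal domain of characteristic zero which is finitely generated over $\ZZ$.

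\begin{theorem}[Main Result]\label{thm1}
Let $R$ be an arithmetic ring and let $X\subset\PP^N_R$ be an $R$-smooth hypersurface of degree $d\geq3$. Then there are only finitely many hyperplanes $H\subset\PP^N_R$ such that $(X,H)$ is a smooth pair.
\end{theorem}

These hyperplanes are the integral points of the complement of the dual variety $X^\vee$, a geometrically irreducible hypersurface in the dual projective space. There is no genericity assumption on $X$ and no exceptional locus. The statement is false for quadrics, because of their automorphisms.

Our second result lets both $X$ and $H$ vary. If $F$ and $\ell$ are their equations, then $g=F/\ell^d$ is a polynomial on the affine space $\PP^N\setminus H$, well defined up to a scalar. We say that the pair \emph{has a simple critical point} if, over the algebraic closure of the fraction field, at least one critical point of $g$ is of type $A$, $D$ or $E$. One nondegenerate critical point is enough.

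\begin{theorem}\label{thm2}
Let $\OO_{K,S}$ be a ring of $S$-integers in a number field. Up to $\mathrm{PGL}_{N+1}(\OO_{K,S})$, there are only finitely many smooth pairs of degree $d$ over $\OO_{K,S}$ which have a simple critical point.
\end{theorem}

This is an analogue, for polynomials in several variables, of the theorem of Birch and Merriman on binary forms \cite{BM}. A general polynomial has only nondegenerate critical points. Hence the $\OO_{K,S}$-points of the parameter space of smooth pairs are not Zariski dense, for all $N\ge 2$, $d\ge3$, $K$ and $S$.

We do not prove the Shafarevich conjecture for hypersurfaces without a marked hyperplane, formulated in \cite{JLo}. That conjecture, for all $N$ and $d$, is equivalent to Theorem \ref{thm2} without its last hypothesis. One implication follows from Theorem \ref{thm1}. For the other, consider the polynomials $g=f+1$ with $f$ a nonsingular form.

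Complements of irreducible divisors in projective space were treated by Faltings \cite{Fa}, Zannier \cite{Za}, Levin \cite{Le} and Ciappi \cite{Ci} when the divisor is a suitable branch locus. Further irreducible divisors with few integral points in their complement are constructed in \cite{AM,CGMP}. Splitting the boundary in an \'etale cover before applying the Subspace Theorem is the method of Corvaja and Zannier \cite{CZ}, and the use of covers goes back to Siegel; see \cite{AM,Fa,GP} for higher dimensions. Twists by characters of unbounded order are central to \cite{LS} and to its analogue for tori \cite{Ji}. Unlike those papers, we need neither $p$-adic Hodge theory nor a big monodromy theorem.

\subsection*{Outline of proof}
Level structures give an affine moduli space $M$ of smooth pairs. We normalise the equations so that the critical values of $g$ have product $1$. Suppose that a positive-dimensional subvariety $Z\subset M$ has dense integral points.
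\begin{enumerate}
\item In the situation of either theorem, the critical values define a generically finite map on $Z$ (Proposition \ref{prop:rigid}).
\item The Subspace Theorem then produces a degeneration in $Z$ along which some critical value is unbounded, and whose monodromy is central after one fixed finite cover (Proposition \ref{prop:central}).
\item For all rational $s$ in an interval, the form $g^{-s}dx$ generates an irreducible local system, on which this monodromy must be scalar. Varying $s$ shows that all critical values grow at the same rate (Proposition \ref{prop:order}). This contradicts the normalisation.
\item Finally, we pass from number rings to arithmetic rings by specialisation in $M$.
\end{enumerate}

\section{The moduli space of smooth pairs}

Put $\mu=(d-1)^N$. Let $(F,\ell)$ be equations of a smooth pair over a $\ZZ[1/d]$-algebra. The leading form of $g=F/\ell^d$ is nonsingular, so the Jacobian algebra $\Jac(g)$ is locally free of rank $\mu$. Let $u$ be the vector of coefficients of the characteristic polynomial of multiplication by $g$ on $\Jac(g)$. The roots of this polynomial are the critical values of $g$, with multiplicities. Their product $c$ is a unit, because $X$ is smooth. Replacing $\ell$ by $\kappa\ell$ multiplies $c$ by $\kappa^{-d\mu}$. We call $(F,\ell)$ \emph{normalised} if $c=1$.

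Let $U$ be the smooth affine variety over $\Qbar$ of normalised equations. The group $G=\mathrm{GL}_{N+1}$ acts on $U$ by substitution and preserves $u$. For a nonsingular form $F$, the stabiliser $\Aut(F)\subset G$ is finite. Moreover there is an isomorphism of representations of $\Aut(F)$
\begin{equation}\label{eq:milnor}
\Jac(F)\,dx_0\cdots dx_N\;\cong\;\mathrm H^N(F^{-1}(1),\CC),
\end{equation}
given by division by $dF$ on an invariant graded complement of the Jacobian ideal \cite{St}. The following construction is a variant of the level structures of \cite{JLo}.

\begin{lemma}\label{lem:moduli}
There are a finite \'etale $G$-equivariant cover $U_1\to U$, pulled back from the space of nonsingular forms $F$, and a principal $G$-bundle $U_1\to M$ with $M$ smooth and affine. Each isomorphism class of pairs is represented by only finitely many points of $M$.
\end{lemma}

\begin{proof}
The parts of $\Jac(F)$ of degrees $0$ and $1$ show that the representation \eqref{eq:milnor} is faithful. By Minkowski's lemma, $\Aut(F)$ therefore acts faithfully on $\mathrm H^N(F^{-1}(1),\ZZ/3)$. Let $U_1$ parametrise points of $U$ together with a basis of this group. Then $G$ acts freely on the affine variety $U_1$, and the quotient map is a principal bundle by Luna's slice theorem.

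If two normalised equations define isomorphic pairs, then after a substitution they are $(F,\ell)$ and $(F,\kappa\ell)$ with $\kappa^{d\mu}=1$. This gives the last assertion.
\end{proof}

Thus $M$ carries a bundle of affine spaces with a function $g$, and $u$ descends to a morphism $u\colon M\to\Aff^\mu$.

We call a set of $\Qbar$-points of an affine variety \emph{integral} if, in some closed embedding into affine space, all their coordinates lie in one ring $\OO_{K,S}$. Images of integral sets under morphisms of affine varieties are integral. By the Chevalley--Weil theorem, so are their preimages under finite \'etale morphisms.

\begin{lemma}\label{lem:lift}
Let $R$ be an arithmetic ring. There is an arithmetic ring $R'\supset R$, with fraction field finite over that of $R$, over which every smooth pair defined over $R$ has normalised equations. The equation $F$ can be chosen to depend only on $X$. If $R=\OO_{K,S}$, the smooth pairs over $R$ are represented by an integral subset of $M$.
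\end{lemma}

\begin{proof}
The Picard group and unit group of an arithmetic ring are finitely generated \cite[Chapter 2, \S7]{La}. After one localisation, $d$ is invertible and all pairs defined over $R$ have equations. After adjoining $d\mu$-th roots of generators of the unit group, we can normalise these equations by scaling $\ell$. The last assertion follows by lifting to $U_1$ and projecting to $M$.
\end{proof}

\section{Integral points and loops at infinity}

We write $\Delta^*$ for a punctured disc. Heights are absolute, and Weil functions $\lambda_v$ are normalised compatibly with field extensions.

We use the Subspace Theorem in the following form \cite[Chapter 7]{BG}. Let $V$ be the space of sections of a base-point-free line bundle $L$ on a geometrically integral projective variety over a number field. For each place $w$ in a finite set, let $\mathcal B_w$ be a basis of $V$. Then the rational points $x$ outside some proper closed subset satisfy
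\begin{equation}\label{eq:subspace}
\sum_w\sum_{\sigma\in\mathcal B_w}\lambda_w(x,\operatorname{div}\sigma)\leq(\dim V+1)\,h_L(x)+O(1).
\end{equation}

\begin{proposition}\label{prop:central}
Let $Z$ be an irreducible affine variety over $\Qbar$ of dimension $r\geq1$ which has a Zariski dense integral subset. Let $u\colon Z\to\Aff^\mu$ be a morphism which is generically finite onto its image. Then there are a smooth connected quasi-projective variety $Z'$, a dominant morphism $Z'\to Z$, and a holomorphic map $\alpha\colon\Delta^*\to Z'(\CC)$ with the following properties.
\begin{enumerate}
\item The map $u\circ\alpha$ is meromorphic at $0$ and has a pole there.
\item For every complex local system of finite rank on $Z(\CC)$, the monodromy along $\alpha$ is central in the monodromy group of its pullback to $Z'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The integral points in the normal locus lift to an integral subset of the normalisation, so we may assume that $Z$ is normal. Choose a dense open $Z^\circ\subset Z$ and a smooth projective compactification $Y$ of $Z^\circ$ with simple normal crossing boundary, such that $u$ extends to a morphism $Y\to\PP^\mu$. Let $B_\infty$ be the pullback of the hyperplane at infinity. Choose a very ample divisor $L$ such that $L+B$ is very ample for every boundary component $B$, and put $h=h_L$. Take $K$ and $S$ large enough for these data and the integral points, with $S$ containing the archimedean places.

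Choose a sequence of integral points $x_i\in Z^\circ$ of which each proper closed subset contains only finitely many. Then $h(x_i)\to\infty$. As $B_\infty$ is big, $h_{B_\infty}(x_i)$ is at least a positive constant times $h(x_i)$ for large $i$. By integrality,
\[
h_{B_\infty}(x_i)=\sum_{v\in S}\lambda_v(x_i,B_\infty)+O(1).
\]
After passing to a subsequence, we obtain a place $v$, a component $B$ of $B_\infty$ and a number $\varepsilon>0$ such that
\begin{equation}\label{eq:close}
\lambda_v(x_i,B)\geq\varepsilon\,h(x_i).
\end{equation}
Fix an integer $T>4/\varepsilon$, and put
\[
m_0=2rT(1+T)^{r-1}\,\frac{L^{r-1}\cdot B}{L^r}.
\]

Let $\pi\colon Y'\to Y$ be the normalisation of $Y$ in a connected finite \'etale Galois cover of $Z$, of degree $n$. We claim that the number $m$ of connected components of $\pi^{-1}(B)$ is at most $m_0$.

Write $\pi^*B=B_1+\dots+B_m$, where the $B_j$ are Cartier divisors with disjoint connected supports. For a large integer $k$, put $a=Tk$ and $V=\mathrm H^0(Y',k\pi^*L)$. Then
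\[
\dim V=n\,L^r\,\frac{k^r}{r!}+O(k^{r-1}).
\]
The restriction of $k\pi^*L$ to the scheme $a\pi^*B$ has a filtration with quotients $\OO_{\pi^*B}(\pi^*(kL-jB))$ for $0\leq j<a$. Multiplication by general sections of $L+B$ and $L$ embeds each quotient in $\OO_{\pi^*B}((k+a)\pi^*L)$. Hence
\[
h^0(a\pi^*B,\,k\pi^*L)\leq nT(1+T)^{r-1}(L^{r-1}\cdot B)\frac{k^r}{(r-1)!}+O(k^{r-1}).
\]
The Galois group permutes the $B_j$ transitively and preserves $\pi^*L$. So the left side equals $m\,h^0(aB_j,k\pi^*L)$ for every $j$. If $m>m_0$, we can therefore fix $k$ such that, for every $j$, the sections vanishing on $aB_j$ form a subspace of $V$ of dimension at least $\frac12\dim V$.

By Chevalley--Weil, the $x_i$ lift to points $x_i'\in Y'(K')$ for a single number field $K'$, over which the $B_j$ are also defined. Let $w$ be a place of $K'$ above $v$. Since the $B_j$ are disjoint, after passing to a subsequence there is an index $j(w)$ with
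\[
\lambda_w(x_i',B_{j(w)})\geq\lambda_w(x_i',\pi^*B)-O(1).
\]
Choose a basis $\mathcal B_w$ of $V$ at least half of whose members vanish on $aB_{j(w)}$. By \eqref{eq:subspace} and \eqref{eq:close},
\[
\tfrac12(\dim V)\,Tk\,\varepsilon\,h(x_i)\leq(\dim V+1)\,k\,h(x_i)+O(1)
\]
for large $i$. This contradicts $T\varepsilon>4$ and proves the claim.

Let $W$ be a tubular neighbourhood of $B(\CC)$, compatible with the other boundary components, and put $W^\circ=W\cap Z^\circ(\CC)$. This is an oriented bundle of punctured discs over a connected base, so the class $\tau$ of a meridian of $B$ is central in $\pi_1(W^\circ)$. Every connected component of $\pi^{-1}(W)$ meets $\pi^{-1}(B)$. As $Y'$ is normal, such a component stays connected when the boundary is removed. Thus $\pi^{-1}(W^\circ)$ has at most $m_0$ components.

It follows that the image of $\pi_1(W^\circ)$ has index at most $m_0$ in every finite quotient of $\pi_1(Z(\CC))$. Its closure in the profinite completion is therefore open, and corresponds to a connected finite \'etale cover $Z_1\to Z$ to which $W^\circ$ lifts. By construction $\tau$ is central in every finite quotient of $\pi_1(Z_1(\CC))$. Finitely generated linear groups are residually finite, so $\tau$ is also central in every linear quotient. Take for $Z'$ the preimage of $Z^\circ$ in $Z_1$, and for $\alpha$ the lift of a small punctured disc transversal to $B$ at a general point.
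\end{proof}

\section{Periods and critical values}

In this section we work over $\CC$. By a \emph{family} we mean a family of smooth pairs, with a choice of the function $g$, over a smooth connected quasi-projective variety. For $s\in\CC$, let $\VV_s$ be the local system on the base with fibres
\[
\mathrm H^N(\Aff^N\setminus\{g=0\},\,\mathcal L_s),
\]
where $\mathcal L_s$ is the rank one local system whose cohomology is computed by the forms $g^{-s}\eta$ with $\eta$ single-valued. Let $\omega_s$ be the class of $g^{-s}dx$, where $dx$ is a translation invariant volume form on $\Aff^N$. We call $s$ \emph{admissible} if it is rational and
\[
N<ds<N+1.
\]

\begin{lemma}\label{lem:hodge}
Let $s$ be admissible. Then $\VV_s$ is a direct summand of the complexification of a polarisable integral variation of Hodge structure, and $\omega_s$ spans the smallest nonzero step of its Hodge filtration. Moreover:
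\begin{enumerate}
\item the smallest sub-local system $\TT_s\subset\VV_s$ whose fibres contain $\omega_s$ is irreducible;
\item if the line spanned by $\omega_s$ is flat, then all pairs in the family are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
The local system $\mathcal L_s$ has finite order. Since $ds\notin\ZZ$, its monodromy around both $X$ and $H$ is nontrivial. Its cohomology therefore agrees with its compactly supported cohomology. So $\VV_s$ is an eigenspace in the pure part of weight $N$ of the cohomology of a cyclic cover of $\PP^N\setminus(X\cup H)$.

We compute the Hodge filtration by Griffiths' method. For $\sigma\in s+\ZZ$, let $\mathcal E^p(\sigma)$ be the sheaf on $\PP^N$ of forms $g^{-\sigma}\eta$ such that $\eta$ is a $p$-form regular off $H$, and $g^{-\sigma}\eta$ vanishes to positive order along $H$ in a logarithmic basis. Let $\{s\}$ be the fractional part of $s$. The comparison of the logarithmic and pole order filtrations along the smooth divisor $X$ \cite[II, \S3]{De70} identifies $F^p\VV_s$ with the hypercohomology in degree $N$ of
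\[
\mathcal E^p(\{s\})\to\mathcal E^{p+1}(\{s\}+1)\to\dots\to\mathcal E^N(\sigma),\qquad\sigma=\{s\}+N-p,
\]
placed in degrees $p,\dots,N$. As $\Omega^1(\log H)\cong\OO(-1)^{\oplus N}$, the terms are sums of line bundles. They have no cohomology in degrees $1,\dots,N-1$. For $1\le p\le N$ we obtain
\begin{equation}\label{eq:hodge}
F^p\VV_s=\frac{\{P\,g^{-\sigma}dx\;:\;\deg P+N<d\sigma\}}
{\{\,\mathrm d(g^{1-\sigma}\iota_a dx)\;:\;\deg a+N-1<d(\sigma-1)\}}.
\end{equation}
Here $P$ is a polynomial, $a$ is a polynomial vector field, and the denominator is omitted if $p=N$.

Take $p=N-\lfloor s\rfloor$, so that $\sigma=s$. Note that $p\geq2$, since $s<(N+1)/3\leq N-1$. Formula \eqref{eq:hodge} shows that $F^{p+1}=0$ and that $F^p$ is the line spanned by $\omega_s$.

By Deligne's theorem \cite[1.12--1.13]{De87}, $\VV_s$ is a direct sum $\bigoplus\TT_i\otimes W_i$ of complex variations of Hodge structure, with $\TT_i$ irreducible and $W_i$ constant. The line bundle $F^p$ must lie in a single $\TT_i\otimes w$, with $w\in W_i$. This proves (1).

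For (2), let $\delta$ be a tangent vector to the base. In local affine coordinates,
\[
\nabla_\delta\,\omega_s=-s\,(\delta g)\,g^{-s-1}dx\in F^{p-1}.
\]
The relations in \eqref{eq:hodge} for $F^{p-1}$ are the forms $(g\operatorname{div}a-s\,a(g))\,g^{-s-1}dx$ with $\deg a\leq1$. So if $\nabla_\delta\,\omega_s$ is a multiple of $\omega_s$, then $\delta g=a(g)+\lambda g$ for an affine vector field $a$ and a scalar $\lambda$. Thus the Kodaira--Spencer map of the family of pairs vanishes identically.
\end{proof}

\subsection{Twisted cycles}\label{sec:cycles}
The closures $\{F=t\ell^d\}$ of the fibres of $g$ are all smooth along $H$ and transversal to it. So $g$ has no vanishing cycles at infinity, and the following standard facts hold uniformly in families; see \cite{Bro}.

Away from its critical values, $g$ is a fibration whose fibre is homotopy equivalent to a wedge of $\mu$ spheres of dimension $N-1$. Rescaling $x$ by $t^{1/d}$ shows that the monodromy around $t=\infty$ has order dividing $d$. Let $D\subset\CC^*$ be a closed topological disc with no critical value on its boundary, and let $b\in\partial D$. Then
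\[
\Phi_D=\mathrm H_N(g^{-1}(D),g^{-1}(b);\CC)
\]
is, after a choice of paths, the direct sum of the vanishing homology groups of the critical points over $D$.

Let $e\in\{0,\infty\}$. Put $k=1$ if $e=0$ and $k=d$ if $e=\infty$. Choose a circle $|t|=\rho$ which separates $e$ from $D$ and from all critical values. Join $b$ to this circle by a path in $\CC^*$ avoiding the critical values. Let $\gamma$ be the loop which follows the path, goes $k$ times anticlockwise around the circle, and returns. It acts trivially on the homology of $g^{-1}(b)$, and it multiplies $t^{-s}$ by $q=\exp(-2\pi iks)$.

Fix a branch of $\log t$ on $D$. For $\varphi\in\Phi_D$, adding to $(1-q)\varphi$ the transport of $\partial\varphi$ along $\gamma$ gives a twisted cycle. This defines a linear map
\[
\theta_s\colon\Phi_D\to\VV_s^\vee.
\]
The period of $\omega_s$ on this cycle is
\[
\Pi_\varphi(s)=(1-q)\int_\varphi g^{-s}dx+\int_\gamma t^{-s}I_\varphi(t)\,dt,
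\qquad I_\varphi(t)=\int_{\partial\varphi(t)}\frac{dx}{dg}.
\]

\begin{lemma}\label{lem:period}
The function $\Pi_\varphi$ is entire. The vanishing homology of each critical point over $D$ contains a class $\varphi$ for which $\Pi_\varphi$ is not identically zero.
\end{lemma}

\begin{proof}
The first assertion is clear, as the chains are compact. The class of $dx$ in the Brieskorn lattice of an isolated critical point is nonzero, since it maps to $1$ in the local Jacobian algebra. This lattice is torsion-free and computes the vanishing cohomology \cite{Bri,Se}. Hence $I_\varphi\not\equiv0$ for some class $\varphi$ vanishing at that point.

Near the circle, $I_\varphi$ is a Laurent series in $t^{1/k}$. For $s\in\frac1k\ZZ$ we have $q=1$, and $\Pi_\varphi(s)$ is $2\pi ik$ times the coefficient of $t^{s-1}$. One of these coefficients is nonzero.
\end{proof}

\subsection{Degenerations with central monodromy}

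\begin{proposition}\label{prop:order}
Consider a family over $Z'$, and a holomorphic map $\alpha\colon\Delta^*\to Z'$ such that $u\circ\alpha$ is meromorphic at $0$. Suppose that, for every admissible $s$, the monodromy $\tau$ along $\alpha$ is central in the monodromy group of $\VV_s$. Then all critical values of $g$ along $\alpha$ have the same order at $0$.
\end{proposition}

\begin{proof}
Let $z$ be the coordinate on $\Delta^*$. After a ramified base change, which replaces $\tau$ by a power, the critical values are nonzero meromorphic functions of $z$. Let $m_0$ be the largest of their orders and $m_\infty$ the smallest.

For $e\in\{0,\infty\}$, put $g_e=z^{-m_e}g$. As $z\to0$, some critical values of $g_e$ converge in $\CC^*$. The others tend to $\infty$ if $e=0$, and to $0$ if $e=\infty$. Choose a disc $D_e\subset\CC^*$ containing the limits in $\CC^*$ in its interior. No critical value of $g_e$ approaches $e$. We can therefore apply the construction of \S\ref{sec:cycles} to $g_e$, with a disc, a circle and a path that are independent of $z$ for small $z$.

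The spaces $\Phi_{D_e}$ form a local system on a smaller punctured disc. Its monodromy operator $A_e$ does not depend on $s$. Since $g^{-s}=z^{-m_es}g_e^{-s}$, the composite
\[
\Phi_{D_e}\xrightarrow{\ \theta_s\ }\VV_s^\vee\longrightarrow\TT_s^\vee
\]
intertwines $\exp(-2\pi im_es)A_e$ with $\tau$. By Lemma \ref{lem:period}, applied at one fixed value of $z$, this composite is nonzero for all but finitely many admissible $s$.

By Lemma \ref{lem:hodge} and Schur's lemma, $\tau$ acts on $\TT_s^\vee$ by a scalar. This scalar is then an eigenvalue of both $\exp(-2\pi im_0s)A_0$ and $\exp(-2\pi im_\infty s)A_\infty$. Consequently $\exp(2\pi i(m_0-m_\infty)s)$ lies in a fixed finite set for infinitely many $s$ in a bounded interval. This forces $m_0=m_\infty$.
\end{proof}

\subsection{Families with constant critical values}

\begin{proposition}\label{prop:rigid}
Consider a family over a curve $C$ on which $u$ is constant. Assume one of the following conditions.
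\begin{enumerate}
\item Every pair in the family has a simple critical point.
\item The hypersurfaces $X$ in the family are all projectively isomorphic.
\end{enumerate}
Then all pairs in the family are isomorphic.
\end{proposition}

\begin{proof}
We show that the line spanned by $\omega_s$ is flat for some admissible $s$, which suffices by Lemma \ref{lem:hodge}. For this we may replace $C$ by a dense open subset of a finite cover. In particular we may assume that the family has global equations $(F,\ell)$. We take $dx=\Omega/\ell^{N+1}$, where $\Omega$ is the standard generator of $\Omega^N_{\PP^N}(N+1)$.

Apply \S\ref{sec:cycles} with $e=0$ and with a disc $D$ containing all critical values. Take the path to be simple and to meet $D$ and the circle only at its ends. As the critical values are constant, these choices work on all of $C$. We obtain a local system $\Phi=\Phi_D$, independent of $s$, and morphisms of local systems $\theta_s\colon\Phi\to\VV_s^\vee$ for all $s\in\CC$.

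These morphisms are isomorphisms. Indeed, $\Aff^N\setminus\{g=0\}$ is homotopy equivalent to the union of $g^{-1}(b)\times S^1$ and the contractible space $g^{-1}(D)$, glued along $g^{-1}(b)$. Its twisted homology in degree $N$ is therefore the kernel of
\[
\Phi\oplus\mathrm H_{N-1}(g^{-1}(b))\to\mathrm H_{N-1}(g^{-1}(b)),\qquad(\varphi,\psi)\mapsto\partial\varphi+(q-1)\psi.
\]
Since $\partial$ is bijective, this kernel consists exactly of the elements $((1-q)\varphi,\partial\varphi)$.

It is enough to find a global section $\varphi$ of $\Phi$ such that $\Pi_\varphi\not\equiv0$ at some point of $C$. For then, for some admissible $s$, the section $\theta_s(\varphi)$ is a nonzero invariant functional on the irreducible local system $\TT_s$. Hence $\TT_s$ has rank one, and it is the line spanned by $\omega_s$.

In case (1), we may assume that there is a section consisting of simple critical points of constant type. Their vanishing homology is a sub-local system of $\Phi$. Its monodromy preserves the integral Seifert form, whose symmetrisation is definite for a simple singularity. So the monodromy is finite, and we may assume that it is trivial. Lemma \ref{lem:period} now provides $\varphi$.

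In case (2), we may assume, after a substitution in $(F,\ell)$, that $F$ is constant. Put $s_0=(N+1)/d$. Then
\[
g^{-s_0}dx=F^{-s_0}\,\Omega
\]
is a twisted form on $\PP^N\setminus X$ which does not depend on $\ell$. Hence $\varphi\mapsto\Pi_\varphi(s_0)$ is a flat global section of $\Phi^\vee$.

We claim that this section is nonzero. The class of $F^{-s_0}\Omega$ on $\PP^N\setminus X$ is nonzero, because its pullback to $F^{-1}(1)$ corresponds under \eqref{eq:milnor} to a nonzero constant. The kernel of restriction to $\PP^N\setminus(X\cup H)$ is the Gysin image of $\mathrm H^{N-2}(H\setminus X,\mathcal L_{s_0})$. The latter group is an eigenspace in the cohomology of the Milnor fibre of $F|_H$, which is a wedge of spheres of dimension $N-1$. It vanishes unless $N=2$ and $\mathcal L_{s_0}$ is trivial. In that case its image is spanned by the class of $H$, which is zero in $\mathrm H^2(\PP^2\setminus X,\CC)$. So $\omega_{s_0}\neq0$, and the claim follows because $\theta_{s_0}$ is surjective.

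Finally, $\Phi$ is semisimple, being isomorphic to $\VV_s^\vee$ for admissible $s$. A nonzero global section of $\Phi^\vee$ is therefore nonzero on some global section $\varphi$ of $\Phi$.
\end{proof}

\section{Proof of the main results}

\begin{theorem}\label{thm:main}
Let $Z\subset M$ be an irreducible closed subvariety with a Zariski dense integral subset. Suppose that, on a dense open subset of $Z$, either every pair has a simple critical point or all the hypersurfaces $X$ are projectively isomorphic. Then $Z$ is a point.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:rigid} and Lemma \ref{lem:moduli}, no curve in this open subset is contracted by $u$. So $u|_Z$ is generically finite onto its image.

Suppose that $\dim Z\geq1$, and take $Z'$ and $\alpha$ from Proposition \ref{prop:central}. The local systems $\VV_s$ are defined on all of $M$, so the monodromy along $\alpha$ is central for each of them. By Proposition \ref{prop:order}, all critical values have the same order along $\alpha$. Their product is $1$, so this order is zero. Then $u\circ\alpha$ is bounded near $0$, a contradiction.
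\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lem:lift}, the pairs in question are represented by an integral subset $\Sigma\subset M$. The scheme of critical points is finite flat over $M$, and the simple critical points form an open subset of it. So having a simple critical point is an open condition on $M$. Theorem \ref{thm:main} applies to every component of the closure of $\Sigma$, and shows that $\Sigma$ is finite. Thus our pairs fall into finitely many classes over $\Qbar$.

It remains to bound the twists of a given pair $P$ over $\OO_{K,S}$. Let $P'$ be a smooth pair over $\OO_{K,S}$ which is isomorphic to $P$ over $\Qbar$. The scheme of linear isomorphisms between two smooth hypersurfaces of degree at least three is finite over the base \cite[\S2.1]{JLo}. Hence so is its closed subscheme $\Isom(P,P')$. This scheme acquires a section over a finite flat extension of $\OO_{K,S}$, and is therefore a torsor under $\Aut(P)$.

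The group scheme $\Aut(P)$ is finite \'etale over $\OO_{K,S'}$ for some finite $S'\supset S$ depending only on $P$. By Hermite--Minkowski, it has finitely many torsors over that ring. So the pairs $P'$ fall into finitely many classes over $K$. Since the $\Isom$ schemes are finite, isomorphisms over $K$ extend over $\OO_{K,S}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
First let $R$ be a ring of $S$-integers. By Lemma \ref{lem:lift} and Theorem \ref{thm:main}, the smooth pairs $(X,H)$ fall into finitely many classes over $\Qbar$. The group of linear automorphisms of $X_{\Qbar}$ is finite, so there are only finitely many $H$.

For general $R$, the hypersurface $X$ need not be defined over $\Qbar$. As in the treatment of abelian hypersurfaces by Javanpeykar and Mathur \cite{JM}, we deal with this by working on a moduli space with level structure in which the ambient variety also varies. We use the following result of Javanpeykar and Litt \cite[\S1.1]{JLi}: if a variety admits a quasi-finite period map, then it receives only finitely many morphisms from a given integral variety that take a given point to a given point.

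This applies to each connected component of $M$. Indeed, fix an admissible $s$ and consider the period map of the integral variation in Lemma \ref{lem:hodge}. Its fibres are algebraic \cite{BBT}, and they contain no curves by Lemmas \ref{lem:hodge} and \ref{lem:moduli}.

Let $R'$ be as in Lemma \ref{lem:lift}. Our pairs then have normalised equations $(F,\ell_H)$ over $R'$, with $F$ fixed. Choose a smooth integral variety $Y$ over $\Qbar$, \'etale over $\Spec(R'\otimes\Qbar)$, on which $F$ has a level structure. Each $H$ now defines a morphism $f_H\colon Y\to M$.

A point $y\in Y(\Qbar)$ maps $R'$ into a ring of $S$-integers. By the case already proved, the hyperplanes $H$ have only finitely many specialisations at $y$. Each of these has finitely many normalised equations, so $f_H(y)$ takes only finitely many values. Hence there are only finitely many morphisms $f_H$.

The morphism $f_H$ determines the pair $(X,H)$ up to isomorphism over the algebraic closure of the function field of $Y$. Over that field $X$ has finitely many linear automorphisms, and $H$ is determined by its base change to it. Therefore there are only finitely many $H$.
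\end{proof}

\end{document}
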